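# Deterministic approximate counting for DNF formulas in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that approximates the number of satisfying assignments of an arbitrary DNF formula within a factor $1\pm\varepsilon$, for every constant or inverse-polylogarithmic $\varepsilon$. Previously, polynomial time was not known even for constant additive error. We also give a deterministic polynomial-time algorithm that finds a solution of any CNF whose solutions have at least inverse-polylogarithmic density. Both results rest on a two-sided form of DNF compression. Finally, we disprove the monotone compression conjectures of Lovett, Solomon and Zhang.

## 1. Introduction

Let $f$ be a DNF with $m$ terms on $n$ variables, and let $V(f)$ be the fraction of assignments satisfying it. Karp and Luby [KL] gave a randomized polynomial-time algorithm approximating $V(f)$ with relative error $\varepsilon$. Removing the randomness is a long-standing problem, studied since Ajtai and Wigderson [AW]. It is the problem for which Gopalan, Meka and Reingold [GMR] developed DNF compression.

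To our knowledge, the best previous deterministic running times, for $m=\mathrm{poly}(n)$ and constant $\varepsilon$, are as follows.

| Task | Previous best | This paper |
|---|---|---|
| $V(f)$ with additive error $\varepsilon$ | $n^{\tilde O(\log\log n)}$ [GMR], improving [LV] | $n^{O(1)}$ |
| $V(f)$ with relative error $\varepsilon$ | $n^{\tilde O(\log n)}$, from [DETT] with additive error $\varepsilon/m$ | $n^{O(1)}$ |
| Solving a CNF with at least $\varepsilon2^n$ solutions | $n^{\tilde O(\log\log n)^2}$ [ST] | $n^{O(1)}$ |

**Theorem 1 (counting).** For every integer $A\ge1$ there is a deterministic algorithm that, given a DNF $f$ and $\varepsilon\in(0,1)$, outputs a number in $[(1-\varepsilon)V(f),(1+\varepsilon)V(f)]$ in time
$$\big(mn\,2^{\varepsilon^{-1/A}}\big)^{O_A(1)}.$$
In particular, the time is polynomial when $\varepsilon\ge(\log mn)^{-A}$. There is no restriction on the width of $f$.

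**Theorem 2 (search).** Within the same time bound, one can deterministically find a satisfying assignment of any $m$-clause CNF that has at least $\varepsilon2^n$ of them.

The algorithm of [GMR] sandwiches a width-$w$ DNF between two width-$w$ DNFs with $(w\log(1/\varepsilon))^{O(w)}$ terms. The lower approximator can be made singly exponential in $w$ [LZ, LWZ]. Lovett, Solomon and Zhang [LSZ] conjectured the same for the upper approximator. We show that the upper approximator can be given a singly exponential *description*, which is all that counting requires.

**Theorem 3 (two-sided compression).** Fix $w\ge1$ and $0<\alpha<1$. For a DNF $g$, let $\bar g$ be the disjunction of all terms $K$ of width at most $w$ such that
$$\Pr[g=0\mid K=1]\le\alpha^22^{-5w}.$$
Then $\bar g$ depends only on the variables of $g$. Every width-$w$ DNF $f$ has a sub-DNF $g$ with at most $\big(64+\frac{16}{w}\log\frac1\alpha\big)^w$ terms such that
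$$g\le f\le\bar g\qquad\text{and}\qquad\Pr[g\ne\bar g]\le\alpha.$$

In [LSZ], a sunflower bound is derived from the monotone version of their conjecture. That bound was later proved unconditionally [ALWZ]. We show that the monotone conjecture is false, even in its weak form [LSZ, Conjectures 1.5 and 5.2]. The $w^{O(w)}$ bound of [GMR] is therefore optimal in the monotone setting.

**Theorem 4.** For infinitely many $w$ there is a monotone width-$w$ DNF $f$ with $V(f)\le1/2$ such that every monotone DNF $g\ge f$ with at most $w^{w/240}$ terms has $V(g)\ge0.9$.

Our algorithm is not polynomial in $1/\varepsilon$, and it is not a pseudorandom generator. We also leave open the literal non-monotone Conjecture 1.4 of [LSZ].

**Outline.** Let $L\approx\log(mn)$. Following [LV, GMR], a DNF of width $O(L)$ can be handled by hashing its variables into $O(L/\log L)$ buckets and fooling DNFs of width $O(\log L)$ in each bucket. This takes polynomial time if each bucket needs only $L^{O(1)}$ sample points. Theorem 3 leaves so few tests to fool that we can construct such a sample by going through all of them (Section 3).

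For relative error, wide terms cannot be deleted. We instead measure width relative to a *reference term*, and use the sampled bits to move the reference closer to the surviving terms. The cost of each move is charged to a ratio of ball sizes, and these charges telescope (Section 4).

**Notation.** Logarithms are binary. A term is a consistent set of literals, and a family of terms is identified with its DNF. For a set $T$ of literals, $\mathrm{var}(T)$ is its set of variables, and $T[J]$ consists of its literals on variables in $J$. For a partial assignment $\rho$, let $V_\rho(\mathcal S)$ be the probability that a uniform extension of $\rho$ satisfies some term of $\mathcal S$.

## 2. Two-sided compression

The following lemma is a form of the main estimate of Lovett, Wu and Zhang [LWZ]. We use their encoding, with entropy in place of hypercontractivity.

**Lemma 5.** Let $T_1,\dots,T_m$ be terms of width at most $w$. Let $p_i$ be the probability that $T_i$ is the first satisfied term. Then $\sum_ip_i^\beta\le(2/\beta)^w$ for $0<\beta<1$.

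*Proof.* Let $E_i$ be the set of points whose first satisfied term is $T_i$. Put each variable in a set $K$ independently with probability $\beta$, and let $\rho$ be a uniform assignment to $K$. Let $q_i$ be the probability that $\rho$ extends to a point of $E_i$.

Suppose $E_i\neq\emptyset$, and let $X$ be uniform on $E_i$. The chain rule gives $H(X_K)\ge\sum_{v\in K}H(X_v\mid X_{<v})$, so $\mathbb E_KH(X_K)\ge\beta H(X)$. The projection of $E_i$ to $K$ has at least $2^{H(X_K)}$ points. By Jensen's inequality,
$$q_i\ge\mathbb E_K\,2^{H(X_K)-|K|}\ge2^{\beta(H(X)-n)}=p_i^\beta.$$

Now suppose $\rho$ extends to a point of $E_i$. Let $\rho'$ extend $\rho$ by setting the remaining literals of $T_i$ true. Then $\rho'$ still extends to a point of $E_i$, so $T_i$ is the first term whose literals are all set true by $\rho'$. Thus $\rho'$ determines $i$, and $\rho$ arises from $\rho'$ by unsetting a subset of $\mathrm{var}(T_i)$. Unsetting one variable multiplies the probability of a partial assignment by $2(1-\beta)/\beta$. Summing over $\rho'$ gives
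$$\sum_iq_i\le\Big(1+\frac{2(1-\beta)}\beta\Big)^w\le(2/\beta)^w.\qquad\square$$

*Proof of Theorem 3.* Deleting from $K$ the literals on variables absent from $g$ does not change $\Pr[g=0\mid K=1]$. Hence $\bar g$ depends only on the variables of $g$. The map $g\mapsto\bar g$ also commutes with renaming variables and with adding unused ones.

Put $\tau=\alpha^42^{-16w}$ and $\theta=\alpha^22^{-5w}$. Let $g$ consist of the terms of $f$ with $p_i>\tau$. By Lemma 5 with $\beta=w/\log(1/\tau)$, their number is at most $\tau^{-\beta}(2/\beta)^w=(4/\beta)^w$, which is the claimed bound. By Lemma 5 with $\beta=1/2$,
$$\Pr[f\ne g]\le\sum_{p_i\le\tau}p_i\le\sqrt\tau\,4^w=2^{-w}\theta.$$
So every term $K$ of $f$ has $\Pr[g=0\mid K=1]\le\theta$, and therefore $f\le\bar g$.

Finally, order the terms of $\bar g$, and let $p'_K$ be the probability that $K$ is its first satisfied term. Applying Lemma 5 to $\bar g$ gives
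$$\Pr[\bar g\ne g]\le\sum_K\min(p'_K,\theta)\le\sqrt\theta\,4^w\le\alpha.\qquad\square$$

## 3. A small sample for very narrow DNFs

In Sections 3–6, fix $A$ and put $B=A+4$. Implicit constants may depend on $A$. Let $L$ be the least power of two that is at least $\log(mn)$, $\varepsilon^{-1/A}$ and a sufficiently large constant $L_0(A)$. Put
$$\eta=L^{-B}.$$
Our goal is running time $2^{O(L)}$.

We first record a standard form of the method of pessimistic estimators [Rag].

**Lemma 6.** Let $X$ have $2^{O(L)}$ independent coordinates, each with $2^{O(L)}$ possible values. Let $E_1,\dots,E_t$ be events, where $t\le2^L$, and let $Z_a\ge\mathbf 1_{E_a}$ be functions of $X$. Suppose the expectation of each $Z_a$, given any prefix of $X$, can be computed exactly in time $2^{O(L)}$. Let $\alpha$ be a fixed negative integer power of $L$. Then in time $2^{O(L)}$ one can list $M=2L/\alpha^2$ values of $X$ among which each $E_a$ has frequency at most $\mathbb EZ_a+\alpha$.

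*Proof.* Put $u_a=\mathbb EZ_a$, and start with weights $\omega_a=1$. By conditional expectations, choose the next value $x$ so that
$$\sum_a\omega_a\frac{1+\alpha Z_a(x)}{1+\alpha u_a}\le\sum_a\omega_a.$$
Then multiply each $\omega_a$ by $(1+\alpha\mathbf 1_{E_a}(x))/(1+\alpha u_a)$. The total weight never exceeds $t$. If $E_a$ occurs $N_a$ times, it follows that $N_a(\alpha-\alpha^2/2)\le L+M\alpha u_a$. Hence $N_a/M\le u_a+\alpha$. $\square$

**Lemma 7.** There is a constant $\delta>0$ with the following property. Put $c=\lfloor\delta\log L\rfloor$. In time $2^{O(L)}$ one can construct a multiset $G\subseteq\{0,1\}^n$ of size $L^{O(1)}$ such that every DNF $f$ of width at most $2c$ satisfies
$$\Pr_{x\in G}[f(x)=1]=(1\pm\eta)V(f).$$

*Proof.* Use Theorem 3 with $w=2c$ and $\alpha=L^{-B-2}$. For a sufficiently small rational $\delta\le1/2$, its bound $s$ on the number of terms satisfies
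$$s\le\big(64+16(B+2)/\delta\big)^{2\delta\log L}\le L^{1/4}.$$
So the sub-DNF $g$ has at most $2cs\le\sqrt L$ variables.

Let $P$ be the set of the first $L^2/\alpha$ primes, and let $U=\max P=L^{O(1)}$. A difference of two distinct indices in $[n]$ has at most $L$ prime factors. Therefore $v\mapsto v\bmod p$ is injective on any given $\sqrt L$ indices for all but an $\alpha$ fraction of $p\in P$.

On variables indexed by $0,\dots,U-1$, consider all DNFs $g$ of width at most $2c$ with at most $s$ terms. Take as tests the functions $g$, $\bar g$ and their complements. Their number is at most
$$4(s+1)(2U+1)^{2cs}\le2^L.$$
Each test depends on at most $\sqrt L$ variables, and its truth table is computable in time $2^{O(L)}$. Lemma 6 gives a multiset $G_0\subseteq\{0,1\}^U$ of size $L^{O(1)}$ that estimates every test within $\alpha$. Define the multiset
$$G=\{(y_{v\bmod p})_{v\in[n]}:y\in G_0,\ p\in P\}.$$

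Given $f$, take $g\le f\le\bar g$ from Theorem 3. If reduction modulo $p$ is injective on the variables of $g$, the points arising from $p$ estimate both $V(g)$ and $V(\bar g)$ within $\alpha$. They therefore estimate $V(f)$ within $2\alpha$. The total additive error is at most $3\alpha\le\eta2^{-2c}$. Finally, either $f\equiv0$, in which case there is no error, or $V(f)\ge2^{-2c}$. $\square$

Fix $c$ and $G$ from now on. Let $R$ be a term and $J$ a set of unassigned variables. To **$R$-sample** $J$, assign $J\cap\mathrm{var}(R)$ uniformly, and copy the rest of $J$ from a fresh uniform element of $G$. An *outcome* consists of these uniform bits and this element of $G$.

**Lemma 8.**

(a) Let $J_1,\dots,J_j$ be disjoint sets of variables unassigned by $\rho$, and let $\rho'$ result from $R$-sampling each of them. If every term of $\mathcal U$ has at most $2c$ variables in each $J_a\setminus\mathrm{var}(R)$, then
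$$(1-\eta)^jV_\rho(\mathcal U)\le\mathbb E\,V_{\rho'}(\mathcal U)\le(1+\eta)^jV_\rho(\mathcal U).$$

(b) If $J$ contains at most $c$ variables of $T\triangle R$, then at most $2^c|G|=L^{O(1)}$ outcomes of $R$-sampling $J$ are consistent with $T$. They can be listed efficiently.

*Proof.* For (a), switch the sets $J_a\setminus\mathrm{var}(R)$ from uniform to $G$, one at a time. With all other variables fixed, the formula has width at most $2c$, so Lemma 7 applies. For (b), $T$ determines the values of all but at most $c$ variables of $J\cap\mathrm{var}(R)$. $\square$

## 4. Counting within a ball

We use the metric
$$d(T,T')=\max(|T\setminus T'|,|T'\setminus T|).$$

**Proposition 9.** Let $\mathcal T$ be a set of at most $2^L$ terms whose widths differ by at most $2L$. Suppose they all lie within distance $L^B$ of some $R_0\in\mathcal T$. Then $V(\mathcal T)$ can be approximated with relative error $L^2\eta$ in deterministic time $2^{O(L)}$.

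We define a random process whose success probability approximates $V(\mathcal T)$, and then compute that probability exactly. The following lemma lets the process discard distant terms. Its bound does not depend on how many terms there are.

**Lemma 10.** Let $C$ be a term and $t$ a positive integer. Suppose $|C\setminus T|\ge t$ for every $T\in\mathcal U$. Then the probability of satisfying $\mathcal U$ while violating at most $t/16$ literals of $C$ is at most $2^{-t/2}V(\mathcal U)$.

*Proof.* Put $s=\lfloor t/16\rfloor$. For each point $x$ in the event, choose $T\in\mathcal U$ satisfied by $x$, and choose $t-s$ literals of $C\setminus T$ satisfied by $x$. Their variables do not occur in $T$. Flipping any subset of these variables gives $2^{t-s}$ points $x'$. Each satisfies $\mathcal U$ and violates at most $t$ literals of $C$.

Given $x'$, the point $x$ is determined by the literals of $C$ that it violates. These form a subset, of size at most $s$, of those violated by $x'$. So each $x'$ arises at most $\sum_{a\le s}\binom ta\le2^{0.34t}$ times. The lemma follows because $0.34t-(t-s)\le-t/2$. $\square$

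### 4.1 Scales and deadlines

Let $\mu=\lfloor\gamma c\rfloor$, where $\gamma\in(0,1)$ is a constant small enough that $(2e\gamma)^c\le\eta$. Then $\mu=\Theta(\log L)$, and
$$\Pr[X>c]\le(2e\mu/c)^c\le\eta\quad\text{for every binomial }X\text{ with }\mathbb EX\le2\mu.\tag{1}$$
Put
$$k=\lceil4096L/\mu\rceil,\qquad\Delta_i=2^i\cdot32ck,\qquad k_0=\lceil\Delta_0/\mu\rceil.$$
Both $k$ and $k_0$ are $O(L/\log L)$, and hence at most $L$. Let $q=O(\log L)$ be the least nonnegative integer with $\Delta_q\ge L^B$.

Let $\mathcal B(T,r)$ be the closed ball of radius $r$ in the original family $\mathcal T$. For $1\le i\le q$, define
$$e_i(T)=\left\lceil\log\frac{|\mathcal B(T,4\Delta_i)|}{|\mathcal B(T,\Delta_i/1024)|}\right\rceil,\qquad
k_i(T)=\left\lceil\frac{256\,(e_i(T)+\log(1/\eta))}{\mu}\right\rceil.$$
We call $k_i(T)$ the *deadline* of $T$ at level $i$. The ratios telescope, as in [FRT], giving $\sum_ie_i(T)\le12L+q$. Consequently
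$$\sum_{i=1}^qk_i(T)\le3072L/\mu+O(\log^2L)\le k.\tag{2}$$

### 4.2 The process

A state at level $i$ is a triple $(\rho,R,\mathcal S)$. Here $\rho$ is a partial assignment, $R\in\mathcal T$ is the reference, and $\mathcal S\subseteq\mathcal B(R,\Delta_i)$ is a set of terms consistent with $\rho$. We start at level $q$ with $(\emptyset,R_0,\mathcal T)$. The process fails as soon as no terms remain.

**Level $i\ge1$.** Write $\Delta=\Delta_i$. For each $j\le k$, greedily choose a maximal set $\mathcal N_j$ of terms of $\mathcal S$ with deadline $j$ and pairwise distances greater than $\Delta/512$. Assign to each $T\in\mathcal S$ with deadline $j$ a *centre* $C(T)\in\mathcal N_j$ within distance $\Delta/512$.

The balls $\mathcal B(C,\Delta/1024)$, for $C\in\mathcal N_j$, are disjoint subsets of $\mathcal B(R,2\Delta)$. That ball lies inside each $\mathcal B(C,4\Delta)$. Hence $\sum_{C\in\mathcal N_j}2^{-e_i(C)}\le1$. The definition of the deadline gives $2^{-j\mu/256}\le\eta2^{-e_i(C)}$ for $C\in\mathcal N_j$, so
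$$|\mathcal N_j|\,2^{-j\mu/256}\le\eta.\tag{3}$$

A *random bucketing* independently puts each unassigned variable into bucket $J_j$ with probability $\mu/\Delta$, for $j=1,\dots,k$, and otherwise into no bucket. This is possible because $k\mu\le\Delta$. Write $J_{\le j}=J_1\cup\dots\cup J_j$. Call $T\in\mathcal S$ *good* if the following conditions hold.

- **(G1)** Each bucket contains at most $c$ variables of $T\triangle R$.
- **(G2)** For $j=k_i(T)$, we have $|(C(T)\setminus T)[J_{\le j}]|\le j\mu/128$.
- **(G3)** For every $j$ and every $C\in\mathcal N_j$ with $d(C,T)>3\Delta/8$, we have $|(C\setminus T)[J_{\le j}]|\ge j\mu/8$.

Lemma 11 below supplies a short list of bucketings. The process performs these steps.

1. Choose a uniform bucketing from the list, and discard the terms that are not good.
2. $R$-sample $J_1,J_2,\dots$ in order, discarding terms as they are falsified. Stop after $J_j$ if some remaining term has deadline $j$.
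3. Let $R'$ be the first such term. Discard all terms at distance greater than $\Delta/2$ from $R'$. Pass to level $i-1$ with the extended assignment, the reference $R'$ and the remaining terms.

Variables in unsampled buckets stay unassigned. A term $T$ survives at most $k_i(T)$ bucket samples at level $i$, because its survival forces the stop. By (2),
$$\text{while any term survives, at most }k\text{ buckets have been sampled at levels }i\ge1.\tag{4}$$

**Level $0$.** A random bucketing now puts each unassigned variable uniformly and independently into one of $k_0$ buckets, and *good* means (G1) only. Choose a uniform bucketing from the list of Lemma 11, discard the terms that are not good, and $R$-sample all the buckets. The process *succeeds* if a good term is satisfied.

**Lemma 11.** At every reachable state, one can compute in time $2^{O(L)}$ a list of $M=2L/\eta^2$ bucketings such that each $T\in\mathcal S$ is good for at least a $1-4L\eta$ fraction of the list.

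*Proof.* Let $Z_T$ count the inequalities that $T$ violates under a random bucketing. Each inequality concerns one binomial count, so the conditional expectations of $Z_T$ are exactly computable. By Lemma 6, it suffices to show that $\mathbb EZ_T\le3L\eta$.

The set $T\triangle R$ has at most $2\Delta_i$ variables. By (1), condition (G1) contributes at most $L\eta$. This settles level $0$.

Now let $i\ge1$, and write $u=j\mu$. The count in (G2) has mean at most $u/512$. By the Chernoff bound and (3), it exceeds $u/128$ with probability at most
$$(e/4)^{u/128}\le2^{-u/256}\le\eta.$$

For (G3), both $C$ and $T$ satisfied (G1) at every earlier level. So each previously sampled bucket contains at most $2c$ variables of $C\triangle T$. By (4), at most $2ck$ literals of $C\setminus T$ have been assigned. Since widths differ by at most $2L$, the number still unassigned is at least
$$3\Delta/8-2L-2ck\ge\Delta/4.$$
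The count in (G3) therefore has mean at least $u/4$. It falls below $u/8$ with probability at most $e^{-u/32}\le2^{-u/256}$. Summing over $C$ and $j$ with (3) gives at most $k\eta$. $\square$

### 4.3 Accuracy

The *value* of a state is $V_\rho(\mathcal S)$. Failure has value $0$ and success has value $1$.

**Lemma 12.** If a level starts with value $W$ and ends with value $W'$, then $|\mathbb EW'-W|\le7L\eta W$.

*Proof.* Let $\mathcal G$ be the set of good terms and put $W_{\mathcal G}=V_\rho(\mathcal G)\le W$. For each extension of $\rho$ satisfying $\mathcal S$, fix one term that it satisfies. Lemma 11 applied to these terms gives
$$\mathbb EW_{\mathcal G}\ge(1-4L\eta)W.\tag{5}$$
At level $0$, the claim now follows from Lemma 8(a).

At level $i\ge1$, fix the bucketing. Imagine sampling all $k$ buckets, and let $\rho_j$ be the assignment after $j$ of them. Put $X_j=V_{\rho_j}(\mathcal G)$. Let $\sigma\le k$ be the time at which the process stops or fails. By Lemma 8(a), $X_j/(1+\eta)^j$ is a supermartingale and $X_j/(1-\eta)^j$ is a submartingale. Optional stopping gives
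$$(1-\eta)^kW_{\mathcal G}\le\mathbb EX_\sigma\le(1+\eta)^kW_{\mathcal G}.\tag{6}$$

It remains to bound the nonnegative loss $X_\sigma-W'$ from step 3. For $C\in\mathcal N_j$, let $\mathcal F_C$ be the set of good terms at distance greater than $3\Delta/8$ from $C$. Let $\mathcal U_{j,C}$ consist of all consistent unions
$$T[J_{\le j}]\cup T',$$
where $T$ is good with deadline $j$ and centre $C$, and $T'\in\mathcal F_C$.

Suppose the process stops at time $j$ with $C(R')=C$. Every term discarded in step 3 belongs to $\mathcal F_C$, since $\Delta/2-\Delta/512>3\Delta/8$. Also, $\rho_j$ satisfies $R'[J_{\le j}]$. So the loss is at most $V_{\rho_j}(\mathcal U_{j,C})$. By (G1), each term of $\mathcal U_{j,C}$ has at most $2c$ variables in each $J_a\setminus\mathrm{var}(R)$. Lemma 8(a) yields
$$\mathbb E[X_\sigma-W']\le\sum_{j,C}\mathbb E\,V_{\rho_j}(\mathcal U_{j,C})\le2\sum_{j,C}V_\rho(\mathcal U_{j,C}).$$

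A point satisfying $\mathcal U_{j,C}$ satisfies $\mathcal F_C$. By (G2), it violates at most $j\mu/128$ literals of $C[J_{\le j}]$. By (G3), each term of $\mathcal F_C$ omits at least $t=\lceil j\mu/8\rceil$ of those literals. Lemma 10, applied on the unassigned variables, gives
$$V_\rho(\mathcal U_{j,C})\le2^{-j\mu/16}W.$$
By (3), the expected loss is at most $2k\eta W$. Combining this with (5) and (6) proves the lemma. $\square$

There are $q+1=O(\log L)$ levels. The success probability is therefore $(1\pm L^2\eta)V(\mathcal T)$.

### 4.4 Running time

We explore the tree of histories in which some term still survives. At a sampling step, we use Lemma 8(b) to list the outcomes consistent with each surviving term, and remove duplicates.

Fix $T\in\mathcal T$. A history in which $T$ survives contains at most $q+1$ choices of bucketing. By (4), it contains at most $k+k_0$ bucket samples. The number of such histories, including partial ones, is at most
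$$O(L)\cdot M^{q+1}(2^c|G|)^{k+k_0}=L^{O(L/\log L)}=2^{O(L)}.$$
Summing over $T$, the explored tree has $2^{O(L)}$ nodes, and each takes time $2^{O(L)}$ to process. All history probabilities have the common denominator $2^nM^{q+1}|G|^{k+k_0}$. We add up the probabilities of the successful histories exactly. This proves Proposition 9. $\square$

## 5. Proof of Theorem 1

Remove contradictory and repeated terms. If none remain, output $0$. Otherwise let $w_0$ be the least width, so that $V(f)\ge2^{-w_0}$. Delete all terms wider than $w_0+2L$. This loses at most $m2^{-w_0-2L}\le2^{-L}V(f)$. Let $V\ge 2^{-w_0}$ be the acceptance probability of the remaining family $\mathcal U$.

We use the standard region-growing technique [LR]. Put $\xi=L^{-A-1}$. While $\mathcal U\ne\emptyset$, do the following.

1. Pick $R\in\mathcal U$, and put $\mathcal U_j=\{T\in\mathcal U:d(T,R)\le3Lj\}$.
2. Use Proposition 9 to compute $a_j=(1\pm\xi)V(\mathcal U_j)$ for $j=0,1,\dots$, until the first $j$ with $a_{j+1}\le(1+\xi)a_j$.
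3. Record $a_j$, call $\mathcal U_j$ a *core*, and remove $\mathcal U_{j+1}$ from $\mathcal U$.

Output the sum $\Sigma$ of the recorded numbers.

We have $V(\mathcal U_j)\le m2^{-w_0}$ and $V(\mathcal U_0)\ge2^{-w_0-2L}$, so $a_j/a_0\le2^{3L+1}$. Step 2 therefore ends with $j=O(L/\xi)$. All radii are $O(L^{A+3})\le L^B$, and $L^2\eta\le\xi$, so Proposition 9 applies. The total time is $2^{O(L)}$.

The removed families partition the terms. The union bound and the stopping rule give
$$V\le\frac{1+\xi}{1-\xi}\,\Sigma.$$
Two terms in different cores have distance greater than $3L$. They are simultaneously satisfied with probability at most $2^{-w_0-3L}$. By the Bonferroni inequality,
$$V\ge\frac{\Sigma}{1+\xi}-m^22^{-w_0-3L}\ge\frac{\Sigma}{1+\xi}-2^{-L}V.$$
Thus $\Sigma=(1\pm O(\xi))V(f)$. Since $L$ is large, the relative error is at most $L^{-A}\le\varepsilon$. $\square$

## 6. Proof of Theorem 2

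We follow the framework of Servedio and Tan [ST], which fixes blocks of variables under the guidance of a counting algorithm. The switching argument below is Razborov's decoding in the form used by Kelley [Kel], whose decoder does not know which variables are free.

Shorten every clause to at most $w=2L$ literals. This creates no new solutions and loses measure at most $2^{-L}$. The negation is a width-$w$ DNF $f$ with $V(f)\le1-\varepsilon+2^{-L}$.

**Lemma 13.** Given a width-$w$ DNF $f$ on $1\le n'\le n$ variables, one can list in time $2^{O(L)}$ partial assignments that each fix at least $n'/(4L^2)$ variables, such that one of them satisfies $V_\rho(f)\le V(f)+2\eta$.

*Proof.* Put $p=L^{-2}$ and $\lambda=2^{-10L}$. Take a $\lambda$-biased distribution on $n'\log(1/p)$ bits, whose support can be listed in time $2^{O(L)}$ [NN]. Give each variable $\log(1/p)$ bits, and put it in $J$ if they are all $1$. Conjunctions have Fourier $\ell_1$-norm $1$, so
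$$\Pr[Q\subseteq J]=p^{|Q|}\pm\lambda\quad\text{for every set }Q.$$

Let $y$ be a uniform assignment outside $J$. The canonical decision tree for $f|_y$ repeatedly takes the first term not yet falsified and queries all its unassigned variables. It stops when that term is satisfied or all terms are falsified. Call $(J,y)$ *bad* if this tree has depth greater than $c$.

For a bad pair, follow a long path up to the end of the term at which the number of queries first exceeds $c$. This gives terms $T^1,\dots,T^r$ with nonempty query sets $Q_1,\dots,Q_r$. Put $a=\sum_{i<r}|Q_i|\le c$ and $b=|Q_r|$, so that $a+b>c$.

A $2^{-a-b}$ fraction of the extensions $x$ of $y$ satisfy every $T^i[Q_i]$. For such an $x$, the first satisfied term is $T^1$. After $Q_1$ is overwritten with the answers on the path, the first satisfied term is $T^2$, and so on.

We can therefore recover $\bigcup_iQ_i$ from $x$ and an advice string, without knowing $J$. For each of the first $a$ queries, the advice gives its position in its term, its answer, and whether it is the last query in that term. It also specifies $Q_r$ as a subset of positions. There are at most $(4w)^a\binom wb$ such strings. A uniform extension of $y$ is a uniform point independent of $J$, so
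$$\Pr[\text{bad}]\le\sum_{a\le c<a+b}2^{a+b}(4w)^a\binom wb\big(p^{a+b}+\lambda\big)
\le(c+1)\Big(\sum_{\ell>c}(16/L)^\ell+\lambda(8w)^c3^w\Big).$$
For large $L$ this is at most $\eta p/8$, because $c\to\infty$.

Also $\Pr[|J|\ge pn'/2]\ge p/2-\lambda>p/8$. By Markov's inequality, some $J$ in the support has $|J|\ge pn'/2$ and $\Pr_y[\text{bad}]\le\eta$. Whenever $(J,y)$ is not bad, $f|_y$ is a width-$c$ DNF. Lemma 7 then gives
$$\mathbb E_{z\in G}V_{z|_J}(f)\le V(f)+2\eta.$$
It suffices to list $z|_J$ for all $z\in G$ and all $J$ in the support with $|J|\ge pn'/2$. $\square$

Use Theorem 1, with $B$ in place of $A$, to estimate $V_\rho(f)$ within $\eta$ for every listed $\rho$. This takes time $2^{O(L)}$. Apply the assignment with the smallest estimate, and repeat.

Each round increases $V(f)$ by at most $4\eta$. After $O(L^3)$ rounds all variables are fixed, and
$$V(f)\le1-\varepsilon+2^{-L}+O(L^3\eta)<1.$$
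The final assignment therefore falsifies $f$ and satisfies the CNF. $\square$

## 7. Proof of Theorem 4

This section has its own notation. Let $N$ be a large power of two, and put
$$q=N^{10},\qquad h=N\log q,\qquad H=Nh\le N^3,\qquad M=N^9,\qquad w=2Mq^2.$$
Then $N^{w/8}\ge w^{w/240}$. We construct certificates containing many independently chosen variables, called petals. A small upper approximator must omit most petals, and omitting a random one causes an error.

**The gadget.** Take two complete binary trees of depth $H$, with a variable on each edge. Take also $N$ tables of variables $y_r(u,v)$, where $r\in[N]$ and $u,v\in\mathbb Z_q$. A leaf is *open* if its root path is all zero. Its *address* is its ancestor at depth $h$, identified with an element of $\mathbb Z_q^N$.

Set $F=0$ exactly when the two trees have open leaves, with addresses $a$ and $b$ respectively, such that $\sum_ry_r(a_r,b_r)\le N/2$. The function $F$ is monotone.

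Let $O_1,O_2$ be the numbers of open leaves. The zero-cluster of a root is a critical branching process, so $\mathbb EO_i=1$ and $\mathbb EO_i^2=1+H/2$. Its probability $s_d$ of reaching depth $d$ satisfies $s_{d+1}=s_d-s_d^2/4$, whence $s_d\le4/d$. In particular, $\pi:=\Pr[F=1]=1-o(1)$.

**An experiment.**

1. Choose a uniform input $x$ and a uniform set $Y\subseteq[N]$ of size $N/2$. Let $Z=[N]\setminus Y$.
2. For $r\in Y$, choose $(a_r,b_r)$ uniformly among the cells where $y_r=1$, or arbitrarily if there are none. For $r\in Z$, choose $(a_r,b_r)$ uniformly.
3. For each $i\in\mathbb Z_q$, let $P_i$ be the root path of a uniform leaf with address $a+i\mathbf 1_Z$ in the first tree. Define $Q_i$ in the second tree using $b+i\mathbf 1_Z$.
4. Form the $q^2$ disjoint *blocks* $X_{ij}=\{y_r(a_r+i,b_r+j):r\in Z\}$. In each block that contains a $1$, choose a uniform variable of value $1$ as its *petal*.
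5. Choose $(i,j)$ uniformly, and obtain $x^-$ from $x$ by zeroing $P_i$, $Q_j$ and $X_{ij}$.

Call a path *clean* if, after zeroing it, all open leaves of its tree have the same address. A given path is unclean with probability at most $4h/(H-h)=o(1)$.

Call the experiment *successful* if the chosen $P_i$ and $Q_j$ are clean, every block has a petal, and every table has density at least $(1-1/N)/2$. Success has probability $1-o(1)$ and implies $F(x^-)=0$.

The law of $x^-$, restricted to success, has density at most
$$\varphi=4N\,O_1O_2\,(1-F)$$
with respect to the uniform measure. To see this, compare with the experiment in which $Y,a,b$ are uniform and $x$ is conditioned on $y_r(a_r,b_r)=1$ for $r\in Y$. On success, the likelihood ratio is at most $(1-1/N)^{-N/2}\le2$. In the comparison experiment, $x^-$ is uniform subject to two independent uniform leaves being open and the cells they address spelling $\mathbf 1_Y$. Its density is at most $O_1O_22^N/\binom N{N/2}\le(N+1)O_1O_2$. This proves the bound. Note that $\mathbb E\varphi^2\le16N^2H^2=o(M)$.

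**A certificate.** When $F(x)=1$, we define, before step 5, a set $S$ of $1$-variables of $x$ that forces $F=1$.

Suppose first that both trees have clean paths among those chosen in step 3, all blocks have petals, and no table is zero. Zero all these clean paths. Let $S$ consist of the edges leaving the two resulting root clusters, the cells $y_r(a_r,b_r)$ for $r\in Y$, and all petals. Each cluster is the union of the clusters obtained by zeroing one clean path at a time. So $S$ confines open leaves to the addresses of step 3. It also supplies $N/2+1$ ones for each pair of those addresses, and hence forces $F=1$.

Otherwise, let $S$ consist of the edges leaving the original root clusters, together with all $1$-cells addressed by pairs of open leaves.

The expected number of non-petal variables in $S$ is $O(qH^2+N)=o(q^2)$. On success we are in the first case. Then $S$ meets $X_{ij}$ only in its petal, and this petal is the only variable of $S$ that is zero in $x^-$.

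**A conjunction of copies.** Let $f_0$ be the disjunction of all monotone terms of width at most $w$ that force $F=1$ in each of $M$ disjoint copies. Then $V(f_0)\le\pi^M$. We claim that every monotone DNF $g\ge f_0$ with at most $N^{w/8}$ terms satisfies
$$V(g)\ge10\pi^M.\tag{7}$$

Run steps 1–4 independently in each copy, conditioned on $F=1$. With probability $1-o(1)$, the union of the certificates has size at most $w$. In that case it contains a term $T$ of $g$.

There are $w/2$ blocks in total. Say that a term *matches* a block if it meets the block exactly in its petal. Before conditioning, and given all the choices of $Y,a,b$, the petals are independent. Each equals any specified variable with probability at most $2/N$. So after conditioning, a fixed term matches at least $w/4$ blocks with probability at most
$$\pi^{-M}2^{w/2}(2/N)^{w/4}=o(N^{-w/8}).$$
With probability $1-o(1)$, therefore, every term of $g$ matches fewer than half the blocks.

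Now perform step 5 in one uniformly chosen copy, and leave the others unchanged. With probability at least $1/2-o(1)\ge1/3$, that copy is successful and $T$ does not match the chosen block. The modified input then still satisfies $T$, and hence $g$.

Restricted to success, the modified input has density at most
$$\Phi=\frac1{M\pi^M}\sum_{\ell=1}^M\varphi(x_\ell)\prod_{\ell'\ne\ell}F(x_{\ell'}).$$
The summands have disjoint supports, so $\mathbb E\Phi^2=\mathbb E\varphi^2/(M\pi^{M+1})=o(\pi^{-M})$. Cauchy–Schwarz gives $1/9\le V(g)\,\mathbb E\Phi^2$, which proves (7).

**A disjunction of copies.** Applying (7) to $g\equiv1$ shows that $\pi^M\le1/10$. Let $f$ be the disjunction of $t=\lfloor\pi^{-M}/2\rfloor\ge0.4\,\pi^{-M}$ disjoint copies of $f_0$. Then $f$ has width at most $w$, and $V(f)\le1/2$.

Let $g\ge f$ be a monotone DNF with at most $N^{w/8}$ terms. Setting all other copies to zero shows that the terms of $g$ lying within any one copy form an upper bound for $f_0$. By (7) and independence,
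$$V(g)\ge1-(1-10\pi^M)^t\ge1-e^{-4}>0.9.\qquad\square$$

## References

- [ALWZ] R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Annals of Mathematics*, 2021.
- [AW] M. Ajtai, A. Wigderson. Deterministic simulation of probabilistic constant depth circuits. FOCS 1985.
- [DETT] A. De, O. Etesami, L. Trevisan, M. Tulsiani. Improved pseudorandom generators for depth 2 circuits. RANDOM 2010.
- [FRT] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. STOC 2003.
- [GMR] P. Gopalan, R. Meka, O. Reingold. DNF sparsification and a faster deterministic counting algorithm. *Computational Complexity*, 2013. arXiv:1205.3534.
- [Kel] Z. Kelley. An improved derandomization of the switching lemma. STOC 2021.
- [KL] R. Karp, M. Luby. Monte-Carlo algorithms for enumeration and reliability problems. FOCS 1983.
- [LR] T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *Journal of the ACM*, 1999.
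- [LSZ] S. Lovett, N. Solomon, J. Zhang. From DNF compression to sunflower theorems via regularity. CCC 2019. arXiv:1903.00580.
- [LV] M. Luby, B. Veličković. On deterministic approximation of DNF. *Algorithmica*, 1996.
- [LWZ] S. Lovett, K. Wu, J. Zhang. Decision list compression by mild random restrictions. STOC 2020. arXiv:1909.10658.
- [LZ] S. Lovett, J. Zhang. DNF sparsification beyond sunflowers. STOC 2019.
- [NN] J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. *SIAM Journal on Computing*, 1993.
- [Rag] P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. *Journal of Computer and System Sciences*, 1988.
- [ST] R. Servedio, L.-Y. Tan. Deterministic search for CNF satisfying assignments in almost polynomial time. FOCS 2017. arXiv:1801.03588.
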